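\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Laplace eigenvalues of unbounded multiplicity on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{58J50 (primary); 35P20, 58J37 (secondary)}
\keywords{Laplace eigenvalue, multiplicity, quasimode, transversality}

\begin{abstract}
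We show that every closed manifold of dimension at least two carries a smooth Riemannian metric whose Laplace eigenvalues have unbounded multiplicities. On a closed surface, we prove that the Duistermaat--Guillemin bound for multiplicities cannot be improved in any conformal class.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec: introduction}

Let $M$ be a closed connected smooth manifold of dimension $n \geqslant 2$ and $g$ be a smooth Riemannian metric on $M$. Let $\Delta_g \geqslant 0$ be the Laplacian on real valued functions. We write
\[
m_g(\lambda) := \dim \ker (\Delta_g - \lambda)
\]
for the multiplicity of $\lambda$. The remainder estimate in Weyl's law \cite{Avakumovic:1956} \cite{Hormander:1968} gives $m_g(\lambda) = O(\lambda^{(n-1)/2})$, and this order is attained by the round sphere. We call $g$ \emph{aperiodic} if the unit vectors tangent to closed geodesics form a set of measure zero. For such metrics the theorem of Duistermaat and Guillemin \cite{DG:1975} gives
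\begin{align}
\label{eq: DG}
m_g(\lambda) = o(\lambda^{(n-1)/2}).
\end{align}
At the other extreme, Uhlenbeck \cite{Uhlenbeck:1976} proved that all eigenvalues of a generic metric are simple.

When $n \geqslant 3$, Colin de Verdi\`ere \cite{CdV:1987} showed that any finite initial part of the spectrum can be prescribed together with its multiplicities (see also \cite{Lohkamp:1996}). When $n = 2$ this is false, since the multiplicity of the $j$-th eigenvalue is bounded in terms of $j$ and the topology \cite{Cheng:1976} \cite{Besson:1980}. These results leave open whether a given $M$ has a \emph{single} smooth metric for which $m_g$ is unbounded. The classical examples, such as spheres and rational flat tori, have large isometry groups, and most manifolds admit no such metrics. On a surface of higher genus one can pull back the round metric by a branched covering, but the result has conical singularities. We prove that the topology is never an obstruction.

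\begin{theorem}
\label{thm: main 1}
Let $\omega$ be a positive function on $(0, \infty)$ which tends to $0$ at infinity. Then there exists a smooth metric $g$ on $M$ such that
\begin{enumerate}
\item every positive integer is the multiplicity of infinitely many eigenvalues;
\item $m_g(\lambda) \geqslant \omega(\lambda) \sqrt{\lambda}$ for infinitely many eigenvalues $\lambda$.
\end{enumerate}
\end{theorem}

To our knowledge, no smooth metric with unbounded multiplicities was known on any surface of genus at least two. The nearest earlier results concern quasimodes attached to stable closed geodesics and invariant tori \cite{Ralston:1976} \cite{CdV:1977} \cite{Lazutkin:1993}. They locate eigenvalues up to errors of size $O(\lambda^{-\infty})$, so they can produce very narrow clusters, but they do not show that the members of a cluster coincide.

For surfaces the growth in Theorem~\ref{thm: main 1} can be reached under the hypothesis of \eqref{eq: DG}.

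\begin{theorem}
\label{thm: main 2}
If $n = 2$, the metric in Theorem~\ref{thm: main 1} can be chosen aperiodic and in any given conformal class.
\end{theorem}

So on every closed surface \eqref{eq: DG} is the best possible bound. The metrics are obtained by perturbation, and for $n = 2$ they can be found arbitrarily close to:
\begin{itemize}
\item any flat metric on the torus, in the $C^\infty$-topology;
\item any nonpositively curved metric containing a flat cylinder, in the $C^\infty$-topology, although such a metric itself satisfies $m_g(\lambda) = O(\sqrt{\lambda}/\log \lambda)$ by \cite{Berard:1977};
\item any metric on an orientable surface, in the $C^1$-topology.
\end{itemize}
We do not determine the largest possible growth when $n \geqslant 3$. Our construction needs small regions of positive curvature, so it does not apply to negatively curved metrics (cf. \cite{Sarnak:2003} for the multiplicity problem in that case).

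We now describe the contents of the paper. In Section~\ref{sec: stable eigenvalues}, we recall the transversality condition of Arnold and Colin de Verdi\`ere \cite{CdV:1988}, which allows us to keep finitely many multiplicities while changing the metric. In Section~\ref{sec: main results}, we state the general form of our results and the inductive step, which creates one more multiple eigenvalue. In Section~\ref{sec: model}, we study a thin band around the equator of a sphere. It carries about $\sqrt{\lambda}$ quasimodes with the same approximate eigenvalue. Such bands were used by Sogge and Zelditch \cite{SZ:2002} in their study of sup norms. We also need that the eigenvalues of the round two-sphere satisfy the transversality condition \cite{CdV:1988}, and we prove this with polynomial bounds. In Section~\ref{sec: inductive step}, we prove the inductive step. The difficulty is that the rest of $M$, and the quasimodes which we do not want, may contribute eigenvalues arbitrarily near to the cluster. We move them away along a one-parameter family of metrics which preserves the multiplicities already constructed. The idea of separating quasimodes from the remaining spectrum by the speed of eigenvalues in a family is due to Hassell \cite{Hassell:2010}. Once the cluster is isolated, a fixed point argument collapses it. In Section~\ref{sec: proof of main theorems}, we repeat this in infinitely many disjoint bands and pass to the limit. Closed geodesics are treated in the appendix.


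\section{Stable eigenvalues}
\label{sec: stable eigenvalues}

\subsection{Flat collars}
\label{subsec: collars}

Let $S^1 = \R/2\pi\Z$ and let $T$ be the flat torus $(\R / 2^{3/4}\pi \Z)^{n-2}$, which is a point if $n = 2$. The eigenvalues of $T$ lie in $\sqrt{2}\,\Z$. A \emph{flat collar} of a metric $g_0$ on $M$ is an embedded copy
\[
\Sigma_0 = I \times S^1 \times T \subseteq M,
\]
where $I$ is a compact interval of positive length, on which $g_0$ is the product metric. We denote its coordinates by $(t, \theta, y)$. A \emph{subcollar} is obtained by replacing $I$ with a compact subinterval of positive length.

We fix $g_0$ and $\Sigma_0$, and denote the volume measure of $g_0$ by $dx$. If $n = 2$, let $\cD = C^\infty(M)$. If $n \geqslant 3$, let $\cD$ be the space of smooth functions on $M$ which are supported in $\Sigma_0$ and independent of $y$. Let $\bar{\cD}$ be the completion of $\cD$ for the sup norm, and for a subcollar $\Sigma$ let $\cD_\Sigma$ be the space of $f \in \cD$ vanishing on $\Sigma$. For $w \in \cD$ with $\|w\|_\infty < 1/2$, we define a metric $g_w$ as follows. If $n = 2$, then $g_w = (1 + w) g_0$. If $n \geqslant 3$, then
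\[
g_w = (1 + w)(dt^2 + d\theta^2) + dy^2
\]
on $\Sigma_0$, and $g_w = g_0$ elsewhere. The bilinear form of $\Delta_{g_w} - \lambda$ on $H^1(M)$ is
\begin{align}
\label{eq: form}
Q_{w, \lambda}(u, v) = \int_M (\nabla u \cdot \nabla v - \lambda uv) \, dx - \int_M w \, e_\lambda(u, v) \, dx, \quad \quad e_\lambda(u, v) := \lambda uv - \nabla_y u \cdot \nabla_y v.
\end{align}
Here the gradients are taken for $g_0$, and $\nabla_y = 0$ if $n = 2$. This expression is affine in $w$ and makes sense for $w \in \bar{\cD}$. We denote its radical by $E(w, \lambda)$. For smooth $w$ it is the $\lambda$-eigenspace of $g_w$.

\subsection{Finite dimensional reduction}

Let $A$ be a bounded self-adjoint operator on a real Hilbert space and $E$ be a finite dimensional invariant subspace. Suppose $\|Au\| \geqslant \gamma \|u\|$ on $E^\perp$ for some $\gamma > 0$, and let $P'$ be the orthogonal projection to $E^\perp$. If $B$ is self-adjoint and $\|B\| \leqslant \gamma/2$, then $P'(A + B)P'$ is invertible on $E^\perp$. For $u, v \in E$ we define
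\[
\Gamma_B u = u - (P'(A + B)P')^{-1} P' B u, \quad \quad \cS_B(u, v) = ((A + B)\Gamma_B u, \Gamma_B v).
\]
The following properties of this Schur complement are standard.

\begin{lemma}
\label{lemma: Schur} \,
\begin{enumerate}
\item $\dim \ker (A + B) \leqslant \dim E$. Equality holds if and only if $\cS_B = 0$, and then $\ker(A + B) = \Gamma_B E$.
\item For unit vectors $u, v \in E$,
\[
\|\Gamma_B u - u\| \leqslant 2\|B\|/\gamma, \quad \quad |\cS_B(u, v) - ((A + B)u, v)| \leqslant 2\|B\|^2/\gamma.
\]
\item $\cS_B$ is real analytic in $B$, and its derivative in the direction $B'$ is $(B' \Gamma_B u, \Gamma_B v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $\Gamma_B u$ is the only element of $u + E^\perp$ which is sent into $E$ by $A + B$. Hence
\[
\cS_B(u, v) = ((A + B)\Gamma_B u, v) = ((A + B)u, v) + (\Gamma_B u - u, Bv).
\]
This gives (1) and (2). The derivative of $\Gamma_B$ takes values in $E^\perp$, which gives (3).
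\end{proof}

For $w \in \cD$ with $\|w\|_\infty < 1/2$, the form $Q_{w, \lambda}$ is represented on $H^1(M)$ by a Fredholm operator, so the lemma applies to it with $E = E(w, \lambda)$. In particular, $\dim E(w, \lambda)$ is upper semicontinuous in $w$ for the sup norm.

\subsection{Stability}

Let $\Sym(E)$ be the space of symmetric bilinear forms on $E$. For a finite set $\Lambda$ of positive numbers we define
\[
R_w: \bar{\cD} \longrightarrow \bigoplus_{\lambda \in \Lambda} \Sym(E(w, \lambda)), \quad \quad f \mapsto \Big( \int_M f \, e_\lambda(\cdot, \cdot) \, dx \Big)_{\lambda \in \Lambda}.
\]

\begin{definition}
\label{def: stable}
A {\bf stable triple} $(w, \Lambda, \Sigma)$ consists of a subcollar $\Sigma$, a function $w \in \cD_\Sigma$ with $\|w\|_\infty < 1/2$, and a finite set $\Lambda$ of positive eigenvalues of $g_w$, such that the restriction of $R_w$ to $\cD_\Sigma$ is surjective.
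\end{definition}

This is the strong Arnold hypothesis of \cite{CdV:1988}, imposed on several eigenvalues at once and with a condition on supports. The triple $(0, \emptyset, \Sigma_0)$ is stable.

\begin{lemma}
\label{lemma: correction}
Suppose $(w_*, \Lambda, \Sigma)$ is a stable triple. There exist a finite dimensional subspace $Z \subseteq \cD_\Sigma$, an open ball $\cB$ about $0$ in $\bar{\cD}$, a constant $C_0$, and a real analytic map $\zeta: \cB \rightarrow Z$ with $\zeta(0) = 0$, such that for $f \in \cB$ the function
\[
\hat{f} := w_* + f + \zeta(f)
\]
has sup norm less than $1/2$ and satisfies the following.
\begin{enumerate}
\item $\dim E(\hat{f}, \lambda) = \dim E(w_*, \lambda)$ for all $\lambda \in \Lambda$, and the restriction of $R_{\hat{f}}$ to $Z$ is bijective.
\item $R_{\hat{f}}(f' + d\zeta_f(f')) = 0$ for all $f' \in \bar{\cD}$.
\item $\|d\zeta_f(f')\|_\infty \leqslant C_0 (\|f'\|_{L^1} + \|f\|_\infty \|f'\|_\infty)$ for all $f' \in \bar{\cD}$.
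\end{enumerate}
\end{lemma}

\begin{proof}
Choose $Z \subseteq \cD_\Sigma$ on which $R_{w_*}$ is bijective. For $w \in \bar{\cD}$ near $w_*$, let $\cS(w)$ be the family of Schur complements of $Q_{w, \lambda}$ on $E(w_*, \lambda)$ for $\lambda \in \Lambda$. By \eqref{eq: form} and Lemma~\ref{lemma: Schur}, at any zero $w$ of $\cS$ the multiplicities are those of $w_*$, and the derivative of $\cS$ is identified with $-R_w$. The implicit function theorem gives $\zeta$ with $\cS(\hat{f}) = 0$. Then (1) holds on a small ball, and (2) follows by differentiation. Since the eigenfunctions of $g_{w_*}$ are smooth, (2) shows $\|d\zeta_0(f')\|_\infty \leqslant C_0 \|f'\|_{L^1}$. Finally $d\zeta$ is Lipschitz near $0$, whence (3).
\end{proof}


\section{Statements of main results}
\label{sec: main results}

We keep the metric $g_0$ and its flat collar. The theorems of the introduction will be deduced from the following one.

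\begin{theorem}
\label{thm: general}
Let $\omega$ be as in Theorem~\ref{thm: main 1}. For any integer $s \geqslant 0$ and $\epsilon > 0$, there exists $w \in \cD$ with $\|w\|_{C^s} < \epsilon$ such that $g_w$ satisfies (1) and (2) of Theorem~\ref{thm: main 1}. If $n = 2$, we can also require $g_w$ to be aperiodic.
\end{theorem}

Its proof rests on the next theorem.

\begin{theorem}
\label{thm: inductive step}
Suppose $(w_*, \Lambda, \Sigma)$ is a stable triple. For any integer $s \geqslant 0$ and $\epsilon > 0$, there exists $\kappa > 0$ with the following property. For all sufficiently large integers $k$ and all integers $1 \leqslant m \leqslant \kappa k$, there is a stable triple $(w, \Lambda \sqcup \{\lambda\}, \Sigma')$ such that
\begin{enumerate}
\item $\|w - w_*\|_{C^s} < \epsilon$;
\item each element of $\Lambda$ has the same multiplicity for $g_w$ as for $g_{w_*}$;
\item $m_{g_w}(\lambda) = m$ and $\kappa k \leqslant \sqrt{\lambda} \leqslant k$.
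\end{enumerate}
\end{theorem}


\section{The spherical model}
\label{sec: model}

Fix an integer $q \geqslant 2$ and let
\[
\rho(t) = \cosh(t/q)^{-2}.
\]
The cylinder $\R \times S^1$ with the metric $\rho(t)(dt^2 + d\theta^2)$ is the round sphere $S^2$ of radius $q$, with the poles removed, divided by the rotation group $\Z/q\Z$. Let
\[
X = (S^2 / (\Z/q\Z)) \times T.
\]
Functions on $X$ are understood as invariant functions on $S^2 \times T$. In this section $\Delta$, $\nabla$, the inner product $\langle \cdot, \cdot \rangle$ and the $L^2$-norm $\| \cdot \|$ are those of $X$. For a large integer $k$ we put
\[
\mu = k(k+1)/q^2, \quad \quad \|u\|_*^2 = \|u\|^2 + \mu^{-1}\|\nabla u\|^2.
\]
The letter $C$ denotes positive constants independent of $k$. A quantity is called \emph{negligible} if it is $O(k^{-a})$ for every $a$.

The eigenvalues of $X$ have the form $l(l+1)/q^2 + \sqrt{2}\, l'$ with integers $l, l' \geqslant 0$. So the $\mu$-eigenspace $\cH$ consists of the invariant spherical harmonics of degree $k$, and they do not depend on $y$. For integers $a, a'$ not both zero we have $|a - \sqrt{2}\, a'| \geqslant (|a| + \sqrt{2}\,|a'|)^{-1}$. Hence every eigenvalue $\nu \neq \mu$ of $X$ satisfies
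\begin{align}
\label{eq: model gap}
\Big| \frac{\nu - \mu}{\nu + \mu} \Big| \geqslant C^{-1} k^{-4}.
\end{align}
Let $\Pi$ be the orthogonal projection to $\cH$.

\subsection{Prescribing matrix coefficients}

\begin{lemma}
\label{lemma: control}
There is a linear map $S \mapsto h_S$ from symmetric operators on $\cH$ to invariant polynomials of degree at most $2k$ on $S^2$, commuting with rotations in $\theta$, such that
\[
\Pi h_S \Pi = S, \quad \quad \|h_S\|_{C^s} \leqslant C_s k^{s + 6} \|S\| \quad \text{for all } s \geqslant 0.
\]
Here $\|S\|$ is the operator norm.
\end{lemma}

\begin{proof}
We first work on the whole sphere with its probability measure. Let $\cH_l$ be the space of real spherical harmonics of degree $l$ and $\Pi_l$ the projection to it. The map $h \mapsto \Pi_k h \Pi_k$ from $\bigoplus_{l = 0}^{k} \cH_{2l}$ to symmetric operators on $\cH_k$ is $SO(3)$-equivariant, and both spaces have dimension $(k+1)(2k+1)$. We give the target the Hilbert--Schmidt norm. By Schur's lemma, the images of the summands are orthogonal and the map multiplies norms on $\cH_{2l}$ by a constant $c_l$.

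Let $P_l$ be the Legendre polynomials and $a_j = 4^{-j}\binom{2j}{j}$, so that $(2j+1)^{-1} \leqslant a_j \leqslant 1$. The formula of Adams \cite{Adams:1878} gives
\[
\frac{1}{2}\int_{-1}^{1} P_{2l} P_k^2 = \frac{1}{2k + 2l + 1} \cdot \frac{a_l^2 \, a_{k-l}}{a_{k+l}} \geqslant (4k+1)^{-4} \quad \quad (0 \leqslant l \leqslant k).
\]
The zonal harmonics $P_{2l}$ and $P_k$ have norm at most $1$, so $c_l \geqslant (4k+1)^{-4}$. Thus the map is bijective. Its inverse $S \mapsto h_S$ is equivariant and satisfies $\|h_S\|_{L^2} \leqslant (4k+1)^4 (2k+1)^{1/2} \|S\|$. The asserted bound follows from Bernstein's inequality $\|h\|_{C^s} \leqslant C_s k^{s+1}\|h\|_{L^2}$ for polynomials of degree at most $2k$.

Now we extend an operator on $\cH$ by zero to $\cH_k$. The extension commutes with $\Z/q\Z$, so $h_S$ is invariant.
\end{proof}

\subsection{Localization near the equator}

Fix $b > 0$ and choose $0 < c < 1/2$ such that
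\begin{align}
\label{eq: choice of c}
(1 - 2c)^2 > \rho(b).
\end{align}
The \emph{frequencies} of a function on $X$ are the integers $j$ such that $e^{ij\theta}$ occurs in its Fourier expansion. In the complexification of $\cH$ each frequency with $|j| \leqslant k/q$ occurs once. Let $\cH^+ \subseteq \cH$ be the subspace with frequencies $|j| \geqslant (1 - c)k/q$. Then $\dim \cH^+ \geqslant ck/q$ for large $k$.

\begin{lemma}
\label{lemma: localization}
Let $b \leqslant b_1 < b_2$ and let $a$ be a positive integer. Suppose $u$ is smooth on $X$ and its frequencies satisfy $|j| \geqslant (1 - 2c)k/q$. Put $F = (\Delta - \mu)u$. Then for large $k$, the $*$-norm of $u$ over $\{|t| \geqslant b_2\}$ is at most
\[
C \big( k^{-a}\|u\| + \|F\|_{L^2(|t| \geqslant b_1)} \big).
\]
\end{lemma}

\begin{proof}
Let $\psi$ be a smooth function of $t$ with values in $[0,1]$, equal to $0$ for $|t| \leqslant b_1$ and to $1$ for $|t| \geqslant b_2$. Since $|\nabla v|^2 \geqslant \rho^{-1}|\partial_\theta v|^2$ and $\rho$ decreases with $|t|$, it follows from \eqref{eq: choice of c} that
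\[
\|\nabla(\psi u)\|^2 \geqslant (1 + \beta)\mu \|\psi u\|^2
\]
for a fixed $\beta > 0$ and large $k$. On the other hand,
\begin{align}
\label{eq: localization identity}
\|\nabla(\psi u)\|^2 - \mu\|\psi u\|^2 = \int \big( \nabla u \cdot \nabla(\psi^2 u) - \mu \psi^2 u^2 \big) + \|u \nabla \psi\|^2,
\end{align}
and the integral equals $\langle \psi F, \psi u \rangle$. Therefore $\|\psi u\|_* \leqslant C(\|\psi F\| + k^{-1}\|u \nabla \psi\|)$. We apply this to $a$ such functions in turn, each equal to $1$ on the support of the next.
\end{proof}

Let $W$ be any subspace of $\cH^+$ and $P_W$ the orthogonal projection of $\cH$ to $W$. We define
\[
V = 1 - h_{P_W}.
\]
By Lemma~\ref{lemma: control},
\begin{align}
\label{eq: V}
\Pi V \Pi = 1 - P_W \text{ on } \cH, \quad \quad \|V\|_{C^s} \leqslant C_s k^{s+6}.
\end{align}
For $Y \in W$ we have $\Pi(VY) = 0$. So there is a unique $z_Y \perp \cH$ such that
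\begin{align}
\label{eq: z}
(\Delta - \mu) z_Y = \mu V Y.
\end{align}

\begin{corollary}
\label{cor: localization}
Suppose $Y \in W$ and $\|Y\| = 1$. Then $z_Y$ is independent of $y$ and $\|z_Y\|_* \leqslant Ck^7$. The $*$-norms of $Y$ and $z_Y$ over $\{|t| \geqslant 3b\}$ are negligible, uniformly in $W$ and $Y$.
\end{corollary}

\begin{proof}
The function $VY$ is a polynomial of degree at most $3k$ on $S^2$, and the other eigenvalues of $S^2$ are at distance at least $2k/q^2$ from $\mu$. This gives the first assertion. By Lemma~\ref{lemma: localization}, $Y$ is negligible over $\{|t| \geqslant 2b\}$. By equivariance, each frequency of $h_{P_W}$ is a sum of two frequencies of $\cH^+$. So each frequency of $VY$, and hence of $z_Y$, is a sum of one or three frequencies of $\cH^+$. Its absolute value is at least $(1 - 2c)k/q$. Thus Lemma~\ref{lemma: localization} applies to $z_Y$ with $b_1 = 2b$ and $b_2 = 3b$.
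\end{proof}


\section{Proof of Theorem~\ref{thm: inductive step}}
\label{sec: inductive step}

\subsection{Inserting a spherical band}
\label{subsec: band}

We apply Lemma~\ref{lemma: correction} to $(w_*, \Lambda, \Sigma)$ and keep its notation. After a translation in $t$, we can choose $b > 0$ such that $\Omega := \{|t| \leqslant 9b\}$ lies in the interior of $\Sigma$ and $C_0 \operatorname{vol}(\Omega) \leqslant 1/200$. We shrink $\cB$ so that $C_0\|f\|_\infty \leqslant 1/200$ on it. Then
\begin{align}
\label{eq: small correction}
\|d\zeta_f(f')\|_\infty \leqslant \frac{1}{100}\|f'\|_\infty \quad \text{for $f \in \cB$ and $f'$ supported in $\Omega$.}
\end{align}
Let $\Sigma' \subseteq \Sigma$ be a subcollar disjoint from $\Omega$. For $4 \leqslant j \leqslant 8$ we fix a smooth function $\chi_j$ of $t$ with values in $[0, 1]$, equal to $1$ for $|t| \leqslant jb$ and to $0$ for $|t| \geqslant (j+1)b$. We extend it by zero to $M$.

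The function
\[
f_0 := \chi_8 \cdot (\rho - 1)
\]
tends to $0$ in $C^\infty(M)$ as $q \rightarrow \infty$. We fix $q \geqslant 2$ such that $f_0 \in \cB$ and $\|\hat{f}_0 - w_*\|_{C^s} < \epsilon$. Since $Z$ has finite dimension, the same two conditions hold for all $f \in \cD$ sufficiently close to $f_0$ in $C^s$. Let $g_1 = g_{\hat{f}_0}$. As $w_*$ and $Z$ vanish on $\Sigma$, the metric $g_1$ agrees with that of $X$ on $\{|t| \leqslant 8b\}$. Functions supported there will be viewed on both $M$ and $X$.

Choose $c$ as in \eqref{eq: choice of c} and put $\kappa = c/q$. Given $k$ and $m$, we take a subspace $W \subseteq \cH^+$ of dimension $m$, and let $V$ be the corresponding function. We set
\begin{align}
\label{eq: parameters}
\begin{split}
& N = n + s + 60, \quad \quad L = k^{21}, \quad \quad \delta_0 = k^{-N}, \\
& \gamma = k^{-n-1}\delta_0, \quad \quad \eta = k\,\delta_0^2 L^2, \quad \quad \tau = \eta/\gamma = k^{-s-16}.
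\end{split}
\end{align}
From now on $k$ is large. The constants may depend on everything chosen before $k$, but not on $k$, $m$ or $W$. Unless we write $dx$, integrals, gradients and norms on $M$ are taken for $g_1$. Let $H$ be the space $H^1(M)$ with the inner product
\[
(u, v)_* = \int_M (uv + \mu^{-1}\nabla u \cdot \nabla v).
\]
We will use the identity
\begin{align}
\label{eq: commutator}
\nabla(\chi_6 u) \cdot \nabla v - \nabla u \cdot \nabla(\chi_6 v) = (u \nabla v - v \nabla u) \cdot \nabla \chi_6
\end{align}
to pass between $M$ and $X$.

\subsection{A spectral gap}

For $0 \leqslant \delta \leqslant \delta_0$, we define
\[
f_\delta = f_0 + \delta \rho \chi_4 (V - L), \quad \quad w_\delta = \hat{f}_\delta, \quad \quad \lambda_\delta = \mu(1 + \delta L).
\]
Let $A(\delta)$ be the bounded self-adjoint operator on $H$ which represents $\mu^{-1}Q_{w_\delta, \lambda_\delta}$. It is real analytic in $\delta$, and
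\begin{align}
\label{eq: variation}
\|A(\delta) - A(0)\| \leqslant C\delta_0 L.
\end{align}
The operator $A(0)$ represents $\int (\mu^{-1}\nabla u \cdot \nabla v - uv)$. By \eqref{eq: commutator} and Corollary~\ref{cor: localization}, $A(0)(\chi_6 Y)$ is negligible for unit vectors $Y \in W$. Consider the subspace
\[
H_0 = \Big\{ u \in H : \int u \chi_6 Y = 0 \text{ for all } Y \in W \Big\}
\]
of codimension $m$, and let $A_0(\delta)$ be the compression of $A(\delta)$ to $H_0$.

\begin{lemma}
\label{lemma: monotonicity}
Suppose $u \in H_0$ is an eigenvector of $A_0(\delta)$ with $\|u\|_* = 1$, whose eigenvalue lies in $[-\delta_0, \delta_0]$. Then
\[
(A'(\delta)u, u)_* \leqslant -1/4.
\]
\end{lemma}

\begin{proof}
Any $v \in H$ can be written as $v_0 + \chi_6 Y$ with $v_0 \in H_0$, $Y \in W$ and $\|v_0\|_* + \|Y\| \leqslant C\|v\|_*$. We estimate $(A(0)u, v_0)_*$ by the eigenvalue equation and \eqref{eq: variation}, and we know that $(u, A(0)(\chi_6 Y))_*$ is negligible. So
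\[
\sigma := \|A(0)u\|_* \leqslant C\delta_0 L.
\]
Define $r \geqslant 0$ by $r^2 = \int (1 - \chi_4)u^2$. The identity \eqref{eq: localization identity} on $M$, with $\psi = 1 - \chi_5$, gives
\begin{align}
\label{eq: exterior energy}
\|\psi u\|_*^2 = 2\|\psi u\|^2 + \mu^{-1}\|u\nabla\psi\|^2 + (A(0)u, \psi^2 u)_* \leqslant 3r^2 + C\sigma.
\end{align}
This bounds the $*$-norm of $u$ over the complement of $\{|t| \leqslant 6b\}$ in $M$.

Next we write $\chi_6 u = u_0 + u_1$ on $X$, where $u_0 \in \cH$ and $u_1 \perp \cH$. Since $u \in H_0$, we have $u_0 \perp W$. By \eqref{eq: commutator} and \eqref{eq: exterior energy},
\[
\Big| \int_X (\mu^{-1}\nabla u_1 \cdot \nabla v - u_1 v) \Big| \leqslant C(r + \sqrt{\sigma})\|v\|_*, \quad \quad v \in H^1(X).
\]
With respect to the $*$-norm, the form on the left has eigenvalues $(\nu - \mu)/(\nu + \mu)$. So \eqref{eq: model gap} implies
\[
\|u_1\|_* \leqslant Ck^4(r + \sqrt{\sigma}).
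\]
We also have $1 \leqslant \|u_0\|_* + \|u_1\|_* + \|(1 - \chi_6)u\|_*$ and $\|u_0\|_*^2 = 2\|u_0\|^2$. Hence $\|u_0\|^2 \geqslant 1/2 - Ck^4(r + \sqrt{\sigma})$. By \eqref{eq: V} we have $\langle Vu_0, u_0 \rangle = \|u_0\|^2$, and therefore
\begin{align}
\label{eq: interior positivity}
\int V (\chi_6 u)^2 \geqslant \frac{1}{2} - Ck^{10}(r + \sqrt{\sigma}).
\end{align}

Now we differentiate \eqref{eq: form}. Let $\zeta'$ be the derivative of $\zeta(f_\delta)$ with respect to $\delta$. Then
\[
-(A'(\delta)u, u)_* = L\int u^2 + \int \chi_4(V - L)\big(u^2 - \mu^{-1}|\nabla_y u|^2\big) + \mu^{-1}\int \zeta' e_{\lambda_\delta}(u, u)\,dx + O(\delta_0 L^2).
\]
Since $V < L$, the part of the second integral involving $\nabla_y u$ is nonnegative. The function $\zeta'$ vanishes on $\Sigma$, and $\|\zeta'\|_\infty \leqslant L/50$ by \eqref{eq: small correction}. Moreover, $dx$ is at most twice the measure of $g_1$. So by \eqref{eq: exterior energy} the third term has absolute value at most $(3r^2 + C\sigma)L/20$. Finally $0 \leqslant \chi_6^2 - \chi_4 \leqslant 1 - \chi_4$, so that
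\[
L + \chi_4(V - L) \geqslant \chi_6^2 V + (L - \|V\|_\infty)(1 - \chi_4).
\]
Together with \eqref{eq: interior positivity}, these estimates give
\[
-(A'(\delta)u, u)_* \geqslant \frac{1}{2} + \Big( \frac{L}{2}r^2 - Ck^{10}r \Big) - Ck^{10}\sqrt{\sigma} - C\delta_0 L^2.
\]
The bracket is at least $-Ck^{20}/L$. By \eqref{eq: parameters}, this quantity and the last two terms tend to $0$.
\end{proof}

\begin{corollary}
\label{cor: gap}
There exists $\delta \in [0, \delta_0]$ such that $\|A(\delta)u\|_* \geqslant \gamma\|u\|_*$ for all $u \in H_0$.
\end{corollary}

\begin{proof}
The eigenvalues of $A(0)$ are $(\nu - \mu)/(\nu + \mu)$, where $\nu$ runs over the eigenvalues of $g_1$. By Weyl's law at most $Ck^n$ of them are less than $3/4$. Let $\alpha_1(\delta) \leqslant \alpha_2(\delta) \leqslant \cdots$ be the min-max values of $A_0(\delta)$. It follows from \eqref{eq: variation} that $\alpha_i(\delta) \geqslant 1/2$ for all $\delta$ when $i > Ck^n$. So the spectrum of $A_0(\delta)$ below $1/2$ is discrete. In this range $\alpha_i$ is piecewise analytic, and each of its one-sided derivatives equals $(A'(\delta)u, u)_*$ for a unit eigenvector $u$ (cf. \cite[Chapter VII]{Kato:1976}). By Lemma~\ref{lemma: monotonicity}, $\alpha_i$ decreases with speed at least $1/4$ whenever $|\alpha_i| \leqslant \delta_0$. Hence the set where $|\alpha_i| \leqslant \gamma$ has length at most $8\gamma$. Since $8Ck^n\gamma < \delta_0$, there is a $\delta$ outside all these sets. Then $\|A(\delta)u\|_* \geqslant \|A_0(\delta)u\|_* \geqslant \gamma\|u\|_*$ on $H_0$.
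\end{proof}

\subsection{The cluster}

We fix this $\delta$ and write $A = A(\delta)$ and $\lambda = \lambda_\delta$. Since $\sqrt{\lambda} \sim k/q$, we have $\kappa k \leqslant \sqrt{\lambda} \leqslant k$ and $\lambda \notin \Lambda$ for large $k$. Let $E$ be the spectral subspace of $A$ for the interval $(-\gamma, \gamma)$.

\begin{lemma}
\label{lemma: cluster}
The restriction of $A$ to $E$ has norm at most $\eta$. There is an isomorphism $\iota: W \rightarrow E$ such that
\[
\|\iota Y - \chi_6 Y\|_* \leqslant C\tau\|Y\|.
\]
\end{lemma}

\begin{proof}
For $Y \in W$ let $u_Y = \chi_6(Y + \delta z_Y)$. On $\{|t| \leqslant 4b\}$ we have
\[
\lambda(1 + w_\delta) = \mu\rho\,(1 + \delta L)(1 + \delta(V - L)) = \mu\rho\,(1 + \delta V + O(\delta_0^2 L^2)).
\]
On $X$, the equation \eqref{eq: z} gives
\[
\mu^{-1}\big(\Delta - \mu(1 + \delta V)\big)(Y + \delta z_Y) = -\delta^2 V z_Y,
\]
whose norm is at most $C\delta_0^2 k^{13}\|Y\|$. By Corollary~\ref{cor: localization}, $u_Y$ is independent of $y$ and the region $|t| \geqslant 3b$ contributes a negligible amount to $Au_Y$. Hence
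\[
\|Au_Y\|_* \leqslant C\delta_0^2 L^2\|Y\| \leqslant \eta\|u_Y\|_*.
\]
It follows that the spectral subspace for $[-\eta, \eta]$ has dimension at least $m$. On the other hand $E \cap H_0 = 0$ by Corollary~\ref{cor: gap}, so $\dim E \leqslant m$. Thus the two spectral subspaces are equal. Let $\iota Y$ be the orthogonal projection of $u_Y$ to $E$. Then $\|\iota Y - u_Y\|_* \leqslant \gamma^{-1}\|Au_Y\|_* \leqslant C\tau\|Y\|$, and $\|u_Y - \chi_6 Y\|_* \leqslant C\delta_0 k^7\|Y\| \leqslant \tau\|Y\|$.
\end{proof}

\subsection{Collapsing the cluster}

We extend symmetric operators $S$ on $W$ by zero to $\cH$, and put
\[
\varphi_S = \rho\chi_4 h_S \in \cD.
\]
Then $\|\varphi_S\|_\infty \leqslant Ck^6\|S\|$. Suppose $\xi \in Z$ and $Y, Y' \in W$ are unit vectors. Since $\xi$ vanishes on $\Sigma$ and $\lambda/\mu = 1 + O(\tau)$, Lemma~\ref{lemma: control} and Corollary~\ref{cor: localization} give
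\begin{align}
\label{eq: control on M}
\mu^{-1}\int (\varphi_S + \xi)\, e_\lambda(\chi_6 Y, \chi_6 Y')\,dx = \langle SY, Y' \rangle + O(\tau\|S\|).
\end{align}

For $\|S\| \leqslant k\eta$, let
\[
w(S) = w_* + f_\delta + \varphi_S + \zeta(f_\delta + \varphi_S),
\]
and let $A + B_S$ be the operator representing $\mu^{-1}Q_{w(S), \lambda}$. The difference $w(S) - w_\delta$ lies in $\varphi_S + Z$, and by \eqref{eq: small correction} its sup norm is at most $Ck^6\|S\|$. So
\[
\|B_S\| \leqslant Ck^7\eta \leqslant \gamma/2.
\]
Hence Lemma~\ref{lemma: Schur} applies to $A$, $E$ and $B_S$. We define a symmetric operator $\Phi(S)$ on $W$ by
\[
\langle \Phi(S)Y, Y' \rangle = \cS_{B_S}(\iota Y, \iota Y').
\]
It is continuous in $S$. By Lemma~\ref{lemma: Schur}~(2), Lemma~\ref{lemma: cluster} and \eqref{eq: control on M},
\[
\|\Phi(S) + S\| \leqslant C\big(\eta + k^7\eta\tau + k^{14}\eta^2/\gamma\big) \leqslant C\eta \leqslant k\eta.
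\]
By Brouwer's theorem, $S \mapsto S + \Phi(S)$ has a fixed point in the ball $\|S\| \leqslant k\eta$. We fix such an $S$, and put $f = f_\delta + \varphi_S$ and $w = \hat{f} = w(S)$. Then $\Phi(S) = 0$, so $\dim E(w, \lambda) = m$ by Lemma~\ref{lemma: Schur}~(1). This is (3) of Theorem~\ref{thm: inductive step}. Part (2) follows from Lemma~\ref{lemma: correction}~(1). Moreover,
\[
\|f - f_0\|_{C^s} \leqslant C(k^{s+21}\delta_0 + k^{s+7}\eta)
\]
tends to $0$, so (1) follows from the choice of $q$ in Section~\ref{subsec: band}.

It remains to check that $(w, \Lambda \sqcup \{\lambda\}, \Sigma')$ is stable. Clearly $w \in \cD_{\Sigma'}$. The isomorphism $\iota' = \Gamma_{B_S} \circ \iota$ from $W$ to $E(w, \lambda)$ satisfies $\|\iota' Y - \chi_6 Y\|_* \leqslant Ck^7\tau\|Y\|$ by Lemma~\ref{lemma: Schur}~(2). For any symmetric operator $S'$ on $W$, consider
\[
f' = \varphi_{S'} + d\zeta_f(\varphi_{S'}) \in \cD_{\Sigma'}.
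\]
The components of $R_w(f')$ indexed by $\Lambda$ vanish by Lemma~\ref{lemma: correction}~(2). By \eqref{eq: small correction} and \eqref{eq: control on M}, the remaining component satisfies
\[
\mu^{-1}\int f' e_\lambda(\iota' Y, \iota' Y')\,dx = \langle S'Y, Y' \rangle + O(k^{13}\tau\|S'\|)
\]
for unit vectors $Y, Y'$. As $k^{13}\tau \rightarrow 0$, we see that $R_w(\cD_{\Sigma'})$ contains the summand $\Sym(E(w, \lambda))$. By Lemma~\ref{lemma: correction}~(1), the subspace $Z \subseteq \cD_{\Sigma'}$ maps onto the quotient by this summand. So $R_w$ is surjective on $\cD_{\Sigma'}$, and Theorem~\ref{thm: inductive step} is proved.


\section{Proof of main theorems}
\label{sec: proof of main theorems}

\subsection{Proof of Theorem~\ref{thm: general}}

We may assume $s \geqslant 2$ and $\epsilon < 1/2$. Let $SM$ be the bundle of tangent rays of $M$, with a fixed smooth positive measure. For a metric $g$ and $\ell > 0$, let $\mathcal{P}_\ell(g) \subseteq SM$ be the set of rays tangent to closed geodesics of length at most $\ell$. The geodesic flow depends continuously on $g$ in the $C^2$-topology, and the lengths of closed geodesics are bounded below locally uniformly in $g$. So $\mathcal{P}_\ell(g)$ is compact, and any neighbourhood of it contains $\mathcal{P}_\ell(g')$ for all $g'$ near $g$. Hence its measure is upper semicontinuous in $g$.

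Choose a sequence $(d_j)$ in which every positive integer occurs infinitely often. We construct stable triples $(w^{(i)}, \Lambda_i, \Sigma_i)$, starting from $(0, \emptyset, \Sigma_0)$. At the $i$-th step we apply Theorem~\ref{thm: inductive step} to add an eigenvalue $\lambda^{(i)}$ of multiplicity $m_i$. If $i = 2j - 1$, we take $m_i = d_j$. If $i$ is even, we take $m_i = \lfloor \kappa k \rfloor$. Since $\kappa$ is fixed before $k$, we can then choose $k$ so large that
\[
m_i \geqslant \frac{\kappa}{2}\sqrt{\lambda^{(i)}} \geqslant \omega(\lambda^{(i)})\sqrt{\lambda^{(i)}}.
\]
When $n = 2$, we complete the step by applying Proposition~\ref{prop: aperiodic}, so that $g_{w^{(i)}}$ is aperiodic.

By upper semicontinuity, there is $\epsilon_i > 0$ such that every $w \in \cD$ with $\|w - w^{(i)}\|_{C^2} < \epsilon_i$ satisfies
\begin{itemize}
\item $\dim E(w, \lambda^{(i)}) \leqslant m_i$;
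\item $\mathcal{P}_i(g_w)$ has measure less than $1/i$, if $n = 2$.
\end{itemize}
Put $\epsilon_0 = \epsilon$. We make the steps so small that
\[
\|w^{(i)} - w^{(i-1)}\|_{C^{s+i}} < 2^{-i}\min(\epsilon_0, \cdots, \epsilon_{i-1}).
\]
Then $w^{(i)}$ converges in $C^\infty(M)$ to some $w \in \cD$ with $\|w\|_{C^s} < \epsilon$, and $w$ satisfies the two conditions above for every $i$. In particular, $g_w$ is aperiodic if $n = 2$. For all $j \geqslant i$ we have $\dim E(w^{(j)}, \lambda^{(i)}) = m_i$. So upper semicontinuity at $w$ gives $\dim E(w, \lambda^{(i)}) \geqslant m_i$. Therefore $m_{g_w}(\lambda^{(i)}) = m_i$ for all $i$, as required.

\subsection{Proof of Theorems~\ref{thm: main 1} and~\ref{thm: main 2}}

The torus of dimension $n - 1$ embeds in $\R^n$ with trivial normal bundle. So $I \times S^1 \times T$ embeds in a coordinate chart of $M$, and its product metric extends to a metric $g_0$ on $M$. Thus Theorem~\ref{thm: main 1} follows from Theorem~\ref{thm: general}. If $n = 2$ and a conformal class is given, we take an isothermal coordinate $z$ and choose $g_0$ in the class equal to $|dz|^2/|z|^2$ on a closed annulus around $z = 0$. This annulus is a flat collar and every $g_w$ is conformal to $g_0$. This proves Theorem~\ref{thm: main 2}.

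Finally we justify the examples in the introduction. After rescaling the metric and $\omega$, any flat cylinder contains a flat collar. This gives the first two. For the third, every metric on a closed orientable surface has a simple closed geodesic, and we can rescale its length to $2\pi$. In Fermi coordinates the metric is $dt^2 + (1 + O(t^2))d\theta^2$. Cutting off the term $O(t^2)$ in a thin strip changes the metric arbitrarily little in $C^1$ and produces a flat collar.


\appendix

\section{Closed geodesics}
\label{sec: closed geodesics}

Let $n = 2$. We show that a stable triple can be made aperiodic without changing its multiplicities.

\begin{proposition}
\label{prop: aperiodic}
Suppose $(w_*, \Lambda, \Sigma)$ is a stable triple. For any integer $s \geqslant 0$ and $\epsilon > 0$, there is a stable triple $(w, \Lambda, \Sigma)$ with the same multiplicities on $\Lambda$, such that $\|w - w_*\|_{C^s} < \epsilon$ and $g_w$ is aperiodic.
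\end{proposition}

\begin{proof}
We use the notation of Lemma~\ref{lemma: correction}. Let $U = M - \Sigma$. Choose $f_1, f_2, \cdots \in C_c^\infty(U)$ whose span is dense in $C_c^\infty(U)$ for the $C^1$-norm, and scale them so that $\sum_j \|f_j\|_{C^{s+j}}$ is small. For $a$ in the cube $[-1, 1]^{\mathbb{N}}$, put
\[
f_a = \sum_j a_j f_j, \quad \quad g^a = g_{\hat{f}_a}.
\]
By Lemma~\ref{lemma: correction}, each $\hat{f}_a$ has all the required properties except possibly aperiodicity. We give the cube the product topology and the uniform product measure. The pairs $(a, \xi)$ such that $\xi \in SM$ is tangent to a closed geodesic of $g^a$ form a countable union of closed sets. The rays tangent to the circles $t = \text{const}$ in $\Sigma$ form a null set. So by Fubini's theorem it suffices to fix any other ray $\xi$, and show that the geodesic of $g^a$ through $\xi$ is closed only for a null set of $a$.

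Suppose it is closed for $a = a^0$. Denote it by $\Upsilon$ and its least period by $\ell^0$. The only closed geodesics in $\Sigma$ are the circles, so $\Upsilon$ meets $U$. Take a short arc orthogonal to $\Upsilon$ at its initial point, and use position and angle as coordinates on the rays based on it. For $a$ near $a^0$, let $\Psi(a) \in \R^2$ be the ray with which the geodesic of $g^a$ through $\xi$ returns to this arc at a time near $\ell^0$. Then $\Psi$ and its partial derivatives are continuous, and
\[
\partial_j \Psi(a^0) = D\big(f_j + d\zeta_{f_{a^0}}(f_j)\big).
\]
Here $D(f) = \pm(J(\ell^0), J'(\ell^0))$, where $J$ solves the linearized geodesic equation
\[
J'' + KJ = \frac{1}{2}\,\partial_{\nu}\Big(\frac{f}{1 + \hat{f}_{a^0}}\Big), \quad \quad J(0) = J'(0) = 0
\]
along $\Upsilon$. In this equation $K$ is the curvature of $g^{a^0}$ and $\partial_\nu$ is the normal derivative.

We claim that $\partial_j\Psi(a^0) \neq 0$ for some $j$. Otherwise, by density $D(f) = -D(d\zeta_{f_{a^0}}(f))$ for all $f \in C_c^\infty(U)$. Since $Z$ has finite dimension, this gives $|D(f)| \leqslant C\|f\|_\infty$. Now $\Upsilon$ has finitely many self-intersections, so we can take a short segment of it in $U$ which is traversed only once. There are functions $f \in C_c^\infty(U)$ of arbitrarily small sup norm which vanish on $\Upsilon$, and whose normal derivative along $\Upsilon$ is a fixed nonzero nonnegative function supported in this segment. They all have the same value $D(f)$, and it is nonzero if the segment is short enough. This contradiction proves the claim.

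Hence on a small box around $a^0$, one coordinate of $\Psi$ is strictly monotone in $a_j$. So the set where $\Psi(a) = \xi$ is null in this box. If $(a, \ell)$ is near $(a^0, \ell^0)$ and the geodesic of $g^a$ through $\xi$ has period $\ell$, then $a$ belongs to this null set. The pairs $(a, \ell)$ for which this geodesic is closed of least period $\ell$ form a separable metric space. They are therefore covered by countably many such neighbourhoods, and the proposition follows.
\end{proof}


\begin{thebibliography}{CdV88}

\bibitem[Ada78]{Adams:1878}
J.~C. Adams, \emph{On the expression of the product of any two Legendre's coefficients by means of a series of Legendre's coefficients}, Proc. Roy. Soc. London \textbf{27} (1878), 63--71.

\bibitem[Ava56]{Avakumovic:1956}
V.~G. Avakumovi\'c, \emph{\"Uber die Eigenfunktionen auf geschlossenen Riemannschen Mannigfaltigkeiten}, Math. Z. \textbf{65} (1956), 327--344.

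\bibitem[B\'er77]{Berard:1977}
P.~B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. \textbf{155} (1977), 249--276.

\bibitem[Bes80]{Besson:1980}
G.~Besson, \emph{Sur la multiplicit\'e de la premi\`ere valeur propre des surfaces riemanniennes}, Ann. Inst. Fourier \textbf{30} (1980), 109--128.

\bibitem[Che76]{Cheng:1976}
S.-Y. Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math. Helv. \textbf{51} (1976), 43--55.

\bibitem[CdV77]{CdV:1977}
Y.~Colin de Verdi\`ere, \emph{Quasi-modes sur les vari\'et\'es riemanniennes}, Invent. Math. \textbf{43} (1977), 15--52.

\bibitem[CdV87]{CdV:1987}
Y.~Colin de Verdi\`ere, \emph{Construction de laplaciens dont une partie finie du spectre est donn\'ee}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{20} (1987), 599--615.

\bibitem[CdV88]{CdV:1988}
Y.~Colin de Verdi\`ere, \emph{Sur une hypoth\`ese de transversalit\'e d'Arnold}, Comment. Math. Helv. \textbf{63} (1988), 184--193.

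\bibitem[DG75]{DG:1975}
J.~J. Duistermaat and V.~W. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. \textbf{29} (1975), 39--79.

\bibitem[Has10]{Hassell:2010}
A.~Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by the author and L.~Hillairet, Ann. of Math. (2) \textbf{171} (2010), 605--618.

\bibitem[H\"or68]{Hormander:1968}
L.~H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. \textbf{121} (1968), 193--218.

\bibitem[Kat76]{Kato:1976}
T.~Kato, \emph{Perturbation theory for linear operators}, second ed., Springer, Berlin, 1976.

\bibitem[Laz93]{Lazutkin:1993}
V.~F. Lazutkin, \emph{KAM theory and semiclassical approximations to eigenfunctions}, with an addendum by A.~I. Shnirelman, Springer, Berlin, 1993.

\bibitem[Loh96]{Lohkamp:1996}
J.~Lohkamp, \emph{Discontinuity of geometric expansions}, Comment. Math. Helv. \textbf{71} (1996), 213--228.

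\bibitem[Ral76]{Ralston:1976}
J.~V. Ralston, \emph{On the construction of quasimodes associated with stable periodic orbits}, Comm. Math. Phys. \textbf{51} (1976), 219--242.

\bibitem[Sar03]{Sarnak:2003}
P.~Sarnak, \emph{Spectra of hyperbolic surfaces}, Bull. Amer. Math. Soc. (N.S.) \textbf{40} (2003), 441--478.

\bibitem[SZ02]{SZ:2002}
C.~D. Sogge and S.~Zelditch, \emph{Riemannian manifolds with maximal eigenfunction growth}, Duke Math. J. \textbf{114} (2002), 387--437.

\bibitem[Uhl76]{Uhlenbeck:1976}
K.~Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. \textbf{98} (1976), 1059--1078.

\end{thebibliography}

\end{document}
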